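\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{A sharp Hardy inequality for arbitrary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The best constant in the generalized Hardy inequality of McGehee, Pigno and Smith is shown to be $\pi$, its value for consecutive frequencies. The proof has two steps, like the rearrangement method for weighted Fourier inequalities, with a logarithmic lower estimate in place of the Jodeit--Torchinsky inequality. The estimate is then applied to Littlewood's problem. A sum of $N$ distinct exponentials has $L^1$ norm at least $\frac{18}{17\pi}(\log N-6)$, which exceeds $\frac13\log N$ for large $N$. The conjectured constant $4/\pi^2$ is obtained when the frequencies lie in an interval of length $N^{1+o(1)}$, and the error is bounded when they have positive density.
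\end{abstract}

\maketitle

\section{Introduction}

Let $a_1<a_2<\dots<a_N$ be integers and let
\begin{equation}\label{f}
f(z)=\sum_{j=1}^Nc_jz^{a_j},\qquad z\in\T.
\end{equation}
What is the least constant $B$ such that
\begin{equation}\label{MPS}
\sum_{j=1}^N\frac{|c_j|}{j}\le B\|f\|_1
\end{equation}
for every choice of $N$, of the frequencies and of the complex coefficients? Here $\T$ is the unit circle. Norms, and integrals written without limits, refer to its normalized Lebesgue measure.

For consecutive frequencies (\ref{MPS}) is Hardy's inequality, and the best constant is $\pi$; see \cite{D}. For arbitrary frequencies, the existence of a finite $B$ is a theorem of McGehee, Pigno and Smith \cite{MPS}, who obtained $B=30$. The best value has, to our knowledge, remained undetermined. We prove that it is $\pi$.

Inequality (\ref{MPS}) was introduced to answer a question of Littlewood \cite{HL}: how small can $\|f\|_1$ be when all the coefficients are $1$? The sum $D_N=1+z+\dots+z^{N-1}$ satisfies
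\begin{equation}\label{Dirichlet}
\|D_N\|_1=\frac4{\pi^2}\log N+O(1),\qquad \frac4{\pi^2}=0.405\ldots,
\end{equation}
and the strong form of Littlewood's conjecture says that $\|f\|_1\ge\|D_N\|_1$. The bound $\|f\|_1\ge(c-o(1))\log N$ with some $c>0$ is due to Konyagin \cite{Ko} and to \cite{MPS}. Stegeman \cite{St} and Yabuta \cite{Y} obtained $c=0.129\ldots$. The largest value we know of is $c=0.170\ldots$, due to Bloom and Green \cite{BG}. Any $B$ in (\ref{MPS}) gives $c=1/B$. Kleme\v s \cite{Kl} proved the strong form for sums with consecutive frequencies and coefficients $\pm1$.

Our strategy resembles the rearrangement method, as organized by Rastegari and Sinnamon \cite{RS}. That method has two steps. The first is a one-parameter family of estimates, due to Jodeit and Torchinsky \cite{JT},
\begin{equation}\label{JT}
\int_0^x(\hat g)^*(t)^2\,dt\le D\int_0^x\bigg(\int_0^{1/t}g^*\bigg)^2\,dt,\qquad x>0,
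\end{equation}
where the star denotes the non-increasing rearrangement and $D$ is a constant. It controls a truncated quadratic mean of the Fourier transform by partial integrals of the data. The second step integrates out the parameter, leaving a Hardy-type inequality in which there is no oscillation. For monotone weights and rearrangement-invariant norms, Saucedo and Tikhonov \cite{ST} have shown that this loses nothing but constants.

We also have two steps, but the first is different, because (\ref{MPS}) is false when the coefficients are put in decreasing order (Example \ref{ExFejer}). The partial sums are taken in the order of the frequencies,
\[
S_j=|c_1|+\dots+|c_j|,\qquad S_0=0,
\]
and the truncated quadratic mean is replaced by $\Lambda(sf)$, $s>0$, where
\[
\Lambda(f)=\int\log(1+|f|^2).
\]
The parameter $s$ is integrated out by means of the identity
\begin{equation}\label{rep}
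t^p=\frac{p\sin(\pi p/2)}{\pi}\int_0^\infty\log(1+s^2t^2)\,\frac{ds}{s^{1+p}},\qquad t\ge0,\quad0<p<2.
\end{equation}
The property of the circle that drives the argument is \emph{Jensen's inequality}: every polynomial $P$ in $z$ satisfies
\begin{equation}\label{Jensen}
\int\log|P|\ge\log|P(0)|.
\end{equation}

Several ingredients have earlier sources. Working inward from one end of the spectrum goes back to Cohen \cite{C}, and damping a test function by an outer function is the device of \cite{MPS}. Subharmonic minorants were used to find sharp constants by Pichorides \cite{P}. By Szeg\H o's theorem, $\Lambda$ is the growth rate of a Toeplitz determinant, and Toeplitz matrices are the basis of the approach in \cite{Kl}.

In Section \ref{Red} we prove the lower estimate for $\Lambda$ and deduce that $B=\pi$. This gives $c=1/\pi=0.318\ldots$ in Littlewood's problem, which is all that (\ref{MPS}) can give.

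Section \ref{Lit} goes further by using both ends of the spectrum. We obtain $c=18/(17\pi)=0.337\ldots$ for all frequencies, and the conjectured value $c=4/\pi^2$ when $a_N-a_1\le N^{1+o(1)}$. We do not prove that $c=4/\pi^2$ for all frequencies, nor the exact inequality $\|f\|_1\ge\|D_N\|_1$.

Other exponents and other groups are treated in Section \ref{Other}, and the examples are in Section \ref{Examples}. The letter $C$ denotes an absolute constant that may change from line to line.

\section{Reduction to a Hardy-type inequality}\label{Red}

For $s\ge0$ set $\ell(s)=2\arsinh(s/2)$. Since $\ell'(s)=(1+s^2/4)^{-1/2}$, the function $\ell$ is concave and
\begin{equation}\label{ell}
s-s^3/24\le\ell(s)\le s.
\end{equation}
Also $\ell(s)\ge s/2$ for $0\le s\le4$, because $\ell(4)>2$.

Our first result takes the place of (\ref{JT}).

\begin{thm}\label{Log}
Let $f$ be as in \eqref{f}, let $s>0$, and put $\ell_j=\ell(s|c_j|)$. Then
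\begin{equation}\label{main}
\Lambda(sf)\ge\sum_{j=1}^N\ell_j(1-e^{-\ell_j})e^{-(\ell_1+\dots+\ell_{j-1})}.
\end{equation}
The $j$th term of this sum is at least
\begin{equation}\label{term}
s^2|c_j|^2\exp\big(-s(S_{j-1}+\tfrac23|c_j|)\big).
\end{equation}
If $|c_1|=\dots=|c_n|=1$ and $0<s\le4$ then, whatever the other coefficients,
\begin{equation}\label{unit}
\Lambda(sf)\ge\ell(s)(1-e^{-n\ell(s)})\ge s\big(1-s^2/24-e^{-ns/2}\big).
\end{equation}
\end{thm}

Integrating in $s$ leads to the main result.

\begin{thm}\label{Hardy}
Let $a_1<a_2<\cdots$ be integers, and let $f\in L^1(\T)$ have Fourier series $\sum_jc_jz^{a_j}$. Then
\[
\sum_j\frac{|c_j|}j\le\pi\|f\|_1.
\]
The constant $\pi$ is best possible.
\end{thm}

Both theorems rest on an estimate for the effect of adding one term at the end of the spectrum.

\begin{lem}\label{Step}
If $g$ is a polynomial with $g(0)=0$, and $c\ge0$, then
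\[
\Lambda(c+g)\ge e^{-\ell(c)}\Lambda(g)+\ell(c)(1-e^{-\ell(c)}).
\]
\end{lem}

\begin{proof}
Write $c=2\sinh\tau$, so that $\ell(c)=2\tau$. For every complex number $w$,
\begin{equation}\label{identity}
1+|c+w|^2=e^{-2\tau}(1+|w|^2)+(1-e^{-2\tau})|e^\tau+w|^2.
\end{equation}
Indeed, the right side expands to
\[
|w|^2+2(e^\tau-e^{-\tau})\re w+e^{2\tau}+e^{-2\tau}-1,
\]
and $e^{2\tau}+e^{-2\tau}-1=1+c^2$. Take $w=g(z)$, use the concavity of the logarithm, and integrate to get
\[
\Lambda(c+g)\ge e^{-2\tau}\Lambda(g)+(1-e^{-2\tau})\int\log|e^\tau+g|^2.
\]
By (\ref{Jensen}), the last integral is at least $2\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Log}]
Let $f_j=\sum_{i\ge j}c_iz^{a_i}$, with $f_{N+1}=0$. Choose $\omega\in\T$ with $\omega c_j=|c_j|$. Then $g=s\omega z^{-a_j}f_{j+1}$ is a polynomial vanishing at the origin. On $\T$ we have $|g|=|sf_{j+1}|$ and $\big|s|c_j|+g\big|=|sf_j|$. Lemma \ref{Step} gives
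\[
\Lambda(sf_j)\ge e^{-\ell_j}\Lambda(sf_{j+1})+\ell_j(1-e^{-\ell_j}),
\]
and iteration proves (\ref{main}).

With $c=2\sinh\tau$ we have
\begin{equation}\label{gain}
\ell(c)(1-e^{-\ell(c)})=c^2\frac{\tau}{\sinh\tau}e^{-\tau}.
\end{equation}
This is at least $c^2e^{-2c/3}$, because
\[
\tau+\log\frac{\sinh\tau}\tau\le\tau+\frac{\tau^2}6\le\frac43\tau+\frac29\tau^3\le\frac43\sinh\tau.
\]
Since $\ell_i\le s|c_i|$, the bound (\ref{term}) follows. For (\ref{unit}), keep the first $n$ terms of (\ref{main}), sum the geometric series, and use (\ref{ell}) together with $\ell(s)\ge s/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hardy}]
The Fej\'er means of $f$ are finite sums with the same frequencies, and their $L^1$ norms are at most $\|f\|_1$. By Fatou's lemma we may therefore assume that $f$ is as in (\ref{f}). The case $p=1$ of (\ref{rep}) gives
\begin{equation}\label{L1}
\pi\|f\|_1=\int_0^\infty\Lambda(sf)\,\frac{ds}{s^2}.
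\end{equation}
Insert (\ref{main}). By (\ref{gain}) and the substitution $s|c_1|=2\sinh\tau$, the first term contributes
\[
2|c_1|\int_0^\infty\frac{\tau}{\tanh\tau}e^{-\tau}\,d\tau\ge2|c_1|.
\]
Use (\ref{term}) for the other terms to get
\begin{equation}\label{quad}
\pi\|f\|_1\ge2|c_1|+\sum_{j=2}^N\frac{|c_j|^2}{S_{j-1}+\frac23|c_j|},
\end{equation}
where terms with $c_j=0$ are read as zero.

The frequencies have now disappeared, and what remains is a Hardy-type inequality for sequences. For $j\ge2$ let $\beta_j=(j(j-1))^{-1/2}$. Then $\sum_{j>i}\beta_j^2=1/i$ for $i\ge1$, and
\[
2\beta_j-\frac23\beta_j^2\ge\frac2{j-\frac12}-\frac2{3j(j-1)}\ge\frac2j,
\]
the last step being equivalent to $j\ge2$. Apply $x^2/y\ge2\beta_jx-\beta_j^2y$ to the $j$th term of (\ref{quad}). This yields
\[
\pi\|f\|_1\ge2\sum_{j=1}^N\frac{|c_j|}j-\sum_{j=2}^N\beta_j^2S_{j-1}.
\]
Interchanging the order of summation shows that the last sum is at most $\sum_i|c_i|/i$, which proves the inequality. Example \ref{ExSharp} shows that $\pi$ cannot be reduced.
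\end{proof}

\section{Explicit constants in Littlewood's problem}\label{Lit}

Throughout this section $f$ is as in (\ref{f}), with $N\ge4$ and $|c_j|=1$ for all $j$. Theorem \ref{Hardy} gives $\|f\|_1\ge\frac1\pi\log N$. Its proof uses only the lower end of the spectrum, and we give two ways of bringing in the upper end. The first needs no assumption on the frequencies.

\begin{thm}\label{Third}
For any frequencies,
\[
\|f\|_1\ge\frac{18}{17\pi}(\log N-6).
\]
\end{thm}

The second reaches the constant in (\ref{Dirichlet}). Its error depends on how quickly the spectrum shrinks as terms are removed from both ends. Put
\[
d_j=a_{N+1-j}-a_j,\qquad1\le j\le N/4,
\]
and let $J$ be the number of distinct values taken by $\lfloor\log_2d_j\rfloor$.

\begin{thm}\label{Sharp}
We have
\[
\|f\|_1\ge\frac4{\pi^2}\log N-CJ,\qquad\text{and}\qquad J\le2+\log_2\frac{2(a_N-a_1)}N.
\]
In particular, $\|f\|_1\ge\|D_N\|_1-C\log(2K)$ if $a_N-a_1\le KN$ with $K\ge1$, and $\|f\|_1\ge(1-o(1))\|D_N\|_1$ if $a_N-a_1\le N^{1+o(1)}$.
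\end{thm}

To prove Theorem \ref{Third} we retain part of what was lost to concavity in Lemma \ref{Step}. The loss is governed by the real part of a polynomial. That real part is itself a sum of exponentials, and its lowest terms come from the highest terms of $f$.

\begin{lem}\label{Point}
For every complex number $k$,
\[
\frac{2\re k}{1+|k|^2}+\frac{17}{16}\log(1+|k|^2)\ge\log|1+k|^2+\frac1{32}\log\big(1+(8\re k)^2\big).
\]
\end{lem}

\begin{proof}
We may assume $k\ne-1$. Put $x=\re k$, $v=1+|k|^2$ and $t=2x/v\in(-1,1]$. Then $|1+k|^2=v(1+t)$. Since $v^2\ge1+2x^2$,
\[
1+64x^2\le v^2+62x^2=v^2\big(1+\tfrac{31}2t^2\big).
\]
It is therefore enough to show that
\[
t-\log(1+t)-\tfrac1{32}\log\big(1+\tfrac{31}2t^2\big)\ge0.
\]
This function vanishes at $t=0$, and its derivative is
\[
\frac{t\,(496t^2-31t+1)}{32(1+t)(1+\frac{31}2t^2)}.
\]
The quadratic in the numerator has no real zeros, so the derivative has the sign of $t$.
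\end{proof}

\begin{proof}[Proof of Theorem \ref{Third}]
Fix $0<s\le1$ and $1\le j\le N/2$, and write $\lambda=17/16$. With $f_j$ as in the proof of Theorem \ref{Log}, set $g=\bar c_jz^{-a_j}f_{j+1}$ and
\[
L(x)=\Lambda(s(x+g)),\qquad0\le x\le1.
\]
Thus $L(0)=\Lambda(sf_{j+1})$ and $L(1)=\Lambda(sf_j)$. Integrate Lemma \ref{Point} over $\T$ with $k=s(x+g)$, and use (\ref{Jensen}), to get
\begin{equation}\label{ode}
\frac{L'(x)}s+\lambda L(x)\ge2\log(1+sx)+\frac1{32}\Lambda\big(4s(\bar g+2x+g)\big).
\end{equation}
The lowest $N-j$ terms of $\bar g+2x+g$ are those of $\bar g$, and their coefficients have modulus one. Since $N-j\ge N/2$, (\ref{unit}) shows that
\[
\Lambda\big(4s(\bar g+2x+g)\big)\ge4s(1-s-e^{-Ns}).
\]
Also $\int_0^12\log(1+sx)\,dx\ge s-s^2/3$. The right side of (\ref{ode}) is non-negative, so multiplying by $se^{\lambda sx}$ and integrating over $[0,1]$ gives
\[
e^{\lambda s}\Lambda(sf_j)-\Lambda(sf_{j+1})\ge\tfrac98s^2(1-s-e^{-Ns})_+.
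\]
Iterate this for $1\le j\le N/2$ and note that
\[
\sum_{1\le j\le N/2}e^{-\lambda sj}\ge\int_1^{N/2}e^{-\lambda sx}\,dx\ge\frac{(1-2s-e^{-Ns/2})_+}{\lambda s}.
\]
The result is
\[
\Lambda(sf)\ge\tfrac{18}{17}s\big(1-3s-2e^{-Ns/2}\big).
\]
Now restrict the integral in (\ref{L1}) to $1/N\le s\le1$. Since $\int_1^\infty e^{-x/2}\,dx/x<3/2$, the theorem follows.
\end{proof}

For Theorem \ref{Sharp} we turn (\ref{unit}) into a test function at each end of the spectrum, and then combine the two. The test functions are controlled in both $L^\infty$ and $L^2$. This is dual to the splitting into $L^1$ and $L^2$ parts that lies behind (\ref{JT}).

\begin{lem}\label{Dual}
For integers $1\le m\le n\le N$ there is a function $g$ with $|g|\le1$, with spectrum in $(-\infty,a_n]$, and with
\[
\re\int f\bar g\ge\frac1\pi\log\frac nm-1+\frac\pi4m\|g\|_2^2.
\]
The same holds with $[a_{N+1-n},\infty)$ in place of $(-\infty,a_n]$.
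\end{lem}

\begin{proof}
Define
\[
\Psi(t)=\frac1\pi\int_0^{1/m}\log(1+s^2t^2)\,\frac{ds}{s^2},\qquad t\ge0.
\]
Then $\Psi'(t)=\frac2\pi\arctan(t/m)$. So $\Psi$ is increasing and convex, and $\Psi(t)\le\min(t,t^2/(\pi m))$. The functional $\Phi(F)=\int\Psi(|F|)$ is convex and continuous on $L^2(\T)$.

Let $H$ be the space of trigonometric polynomials with spectrum in $(a_n,\infty)$. For $h\in H$, (\ref{unit}) applies to $f+h$ and gives
\[
\Phi(f+h)\ge\frac1\pi\int_{1/n}^{1/m}\big(1-s^2/24-e^{-ns/2}\big)\frac{ds}s\ge\kappa,\qquad\text{where }\kappa=\frac1\pi\log\frac nm-1.
\]
Separate the open convex set $\{(F,r):r>\Phi(F)\}$ from $(f+H)\times\{\kappa\}$ by the Hahn--Banach theorem. This produces a continuous real-affine minorant of $\Phi$ that is at least $\kappa$ on $f+H$, and hence is constant there. In other words, there is a $g\in L^2$, orthogonal to $H$, such that
\[
\Phi(F)\ge\kappa+\re\int(F-f)\bar g,\qquad F\in L^2.
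\]
Because $\Phi(F)\le\|F\|_1$, replacing $F$ by large multiples of itself shows that $\re\int F\bar g\le\|F\|_1$ for all $F$. Hence $|g|\le1$. Taking $F=\frac\pi2mg$ and using $\Phi(F)\le\|F\|_2^2/(\pi m)$ gives the stated inequality. For the last assertion, apply the first to $f(\bar z)$.
\end{proof}

The next two lemmas estimate the part of $\|f\|_1$ that lies between two heights. Set
\[
I(m,n)=\int_{\{m<|f|\le n\}}|f|\qquad\text{and}\qquad q(y)=y\Lambda(f/y),\quad y>0.
\]
Since $\log(1+x)\ge x/2$ for $0\le x\le1$,
\begin{equation}\label{q}
\int_{\{|f|\le y\}}|f|^2\le2y\,q(y)\qquad\text{and}\qquad y\,\big|\{|f|>y\}\big|\le2q(y).
\end{equation}

\begin{lem}\label{Band}
If $1\le m\le n\le N/4$ are integers and $d_m<2d_n$, then
\[
I(m,n)\ge\frac4{\pi^2}\log\frac nm-C\big(1+q(m)+q(n)\big).
\]
\end{lem}

\begin{proof}
Let $g_1$ and $g_2$ be given by Lemma \ref{Dual}, with spectra in $(-\infty,a_n]$ and $[a_{N+1-n},\infty)$ respectively. Put $X=\sqrt m\,(\|g_1\|_2+\|g_2\|_2)$.

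We first damp these functions where $f$ is large. Let $h$ be the outer function with $|h|^2=(1+|f|^2/n^2)^{-1}$ on $\T$ and $h(0)>0$. Then $|h|\le\min(1,n/|f|)$ and
\[
\|1-h\|_2^2\le2-2h(0)\le-2\log h(0)=q(n)/n.
\]
The functions $u=\bar hg_1$ and $v=hg_2$ satisfy the same spectral restrictions as $g_1$ and $g_2$. Only the lowest $n$ terms of $f$ contribute to its pairing with $u-g_1$, so that pairing has modulus at most $\sqrt n\,\|1-h\|_2\le\sqrt{q(n)}$. The same bound holds for $v-g_2$. Hence
\begin{equation}\label{lower}
\frac2\pi\re\int f\,\overline{(u+v)}\ge\frac4{\pi^2}\log\frac nm-\frac4\pi\big(1+\sqrt{q(n)}\big)+\frac{X^2}4.
\end{equation}

Next we combine $u$ and $v$ into one function bounded by $1$. For $|\alpha|,|\beta|<1$ define
\[
\Xi(\alpha,\beta)=\frac2\pi\sum_{\nu=0}^\infty\frac{(-1)^\nu}{2\nu+1}\big(\alpha^{\nu+1}\bar\beta^\nu+\beta^{\nu+1}\bar\alpha^\nu\big).
\]
If $\alpha\in\T$ and $\beta=\alpha e^{i\phi}$ with $|\phi|<\pi$, then $(\alpha+\beta)/|\alpha+\beta|=\alpha e^{i\phi/2}$. The Fourier series of $e^{i\phi/2}$ shows that $\Xi$ is the Poisson integral of this unimodular function on $\T^2$. Thus $|\Xi|\le1$. When $|\alpha|,|\beta|\le1/2$ the series gives $|\Xi|\le|\alpha|+|\beta|$, so in all cases
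\[
|\Xi(\alpha,\beta)|\le\min\big(1,2|\alpha|+2|\beta|\big).
\]
For $0<r<1$ write
\[
G=\Xi(ru,rv)=\frac{2r}\pi(u+v)+R.
\]
Then $\|G\|_2\le2X/\sqrt m$, $\|R\|_2\le3X/\sqrt m$, and $|G|\le\min(1,4n/|f|)$.

The series for $R$ converges uniformly. The spectrum of $u\bar v$ lies in $(-\infty,-d_n]$, so for $\nu\ge1$ the spectrum of $u^{\nu+1}\bar v^\nu$ lies in $(-\infty,a_n-d_n]$. This is to the left of $a_m$, because
\[
a_n-a_m\le d_m-d_n<d_n.
\]
In the same way, the spectrum of $v^{\nu+1}\bar u^\nu$ lies to the right of $a_{N+1-m}$. So fewer than $2m$ terms of $f$ contribute to $\int f\bar R$, and
\[
\bigg|\int f\bar R\bigg|\le\sqrt{2m}\,\|R\|_2\le5X.
\]
Splitting the circle at the heights $m$ and $n$, and using (\ref{q}), we also get
\[
\int|f||G|\le3\sqrt{q(m)}\,X+I(m,n)+8q(n).
\]
These two bounds do not depend on $r$. Let $r\to1$ and compare with (\ref{lower}):
\[
I(m,n)\ge\frac4{\pi^2}\log\frac nm-\frac4\pi\big(1+\sqrt{q(n)}\big)-8q(n)+\frac{X^2}4-\big(5+3\sqrt{q(m)}\big)X.
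\]
The last two terms together are at least $-(5+3\sqrt{q(m)})^2$.
\end{proof}

Call a number $y=2^i$, $i\in\mathbb Z$, \emph{good} if $q(y)\le12$. Since $|f|\le N$, all sufficiently small and all sufficiently large powers of $2$ are good.

\begin{lem}\label{Gap}
If $m<n$ are consecutive good numbers, then $I(m,n)\ge\log_2(n/m)-25$.
\end{lem}

\begin{proof}
Put $\omega_y(t)=y\log(1+t^2/y^2)$, and let $\Omega(t)$ be the sum of $\omega_y(t)$ over the powers of two $y$ in $[m,n]$.

If $t\le m$, then $\Omega(t)\le2t^2/m\le4\omega_m(t)$. If $t>n$, then
\[
\omega_y(t)\le y\log(1+t^2/n^2)+2y\log(n/y),
\]
so $\Omega(t)\le2\omega_n(t)+4n\log2\le6\omega_n(t)$. If $m<t\le n$, the terms with $y\ge t$ contribute at most $2t$. By the previous case, the remaining terms contribute at most $6\omega_{y_0}(t)\le10t$, where $y_0$ is the largest power of two less than $t$. So $\Omega(t)\le12t$ in this case.

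Taking $t=|f|$ and integrating gives
\[
\sum_yq(y)\le12\big(I(m,n)+q(m)+q(n)\big)\le12\big(I(m,n)+24\big).
\]
The sum on the left has $\log_2(n/m)-1$ terms greater than $12$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
The bound for $J$ holds because $N/2<d_j\le a_N-a_1$.

Group the good numbers $y$ in $[1,N/4]$ according to the value of $\lfloor\log_2d_y\rfloor$. There are at most $J$ groups. Since $d_j$ decreases, each group consists of consecutive good numbers. List in increasing order the largest good number below $1$, the first and last members of each group, and the smallest good number above $N/4$.

Two neighbours $m<n$ in this list are either consecutive good numbers or members of the same group. In the second case $d_m<2d_n$. By Lemma \ref{Gap} or Lemma \ref{Band},
\[
I(m,n)\ge\frac4{\pi^2}\log\frac nm-C.
\]
There are at most $2J+1$ such pairs, and the corresponding sets $\{m<|f|\le n\}$ are disjoint. Adding the inequalities gives
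\[
\|f\|_1\ge\frac4{\pi^2}\log\frac N4-C(2J+1).
\]
Since $J\ge1$, this is the required bound. The remaining statements follow from (\ref{Dirichlet}).
\end{proof}

\section{Other exponents and other groups}\label{Other}

We return to arbitrary coefficients. Integrating Theorem \ref{Log} against other powers of $s$ bounds $\|f\|_p$ from below by a Hardy operator. This extends the Hardy--Littlewood coefficient inequality for $H^p$ (see \cite{D}) to arbitrary frequencies, including the range $p<1$.

\begin{thm}\label{Lp}
If $0<p<2$ and $f$ is as in \eqref{f}, then
\[
\max\bigg(\sum_{j=1}^N\frac{S_j^p}{j^2},\ \sum_{j=1}^Nj^{p-2}|c_j|^p\bigg)\le\frac{16\pi}{p\sin(\pi p/2)\,\Gamma(2-p)}\|f\|_p^p.
\]
\end{thm}

\begin{proof}
Let $Q=\sum_j|c_j|^2S_j^{p-2}$, omitting terms with $c_j=0$. Theorem \ref{Log} gives $\Lambda(sf)\ge s^2\sum_j|c_j|^2e^{-sS_j}$, so by (\ref{rep}),
\[
\|f\|_p^p\ge\frac{p\sin(\pi p/2)\,\Gamma(2-p)}\pi\,Q.
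\]
Let $Y=\sum_{j\le N}S_j^pj^{-2}$. We have $S_j^p-S_{j-1}^p\le2|c_j|S_j^{p-1}$ and $\sum_{i\ge j}i^{-2}\le2/j$. Summation by parts and the Cauchy--Schwarz inequality give
\[
Y\le4\sum_j\frac{|c_j|S_j^{p-1}}j\le4Q^{1/2}Y^{1/2}.
\]
Thus $Y\le16Q$. By H\"older's inequality, $\sum_jj^{p-2}|c_j|^p\le Q^{p/2}Y^{1-p/2}\le16Q$.
\end{proof}

Now replace $\T$ by a compact connected abelian group, and give its dual a translation-invariant total order. Jensen's inequality holds for trigonometric polynomials with non-negative spectrum, with $P(0)$ read as the constant term; see \cite[Chapter 8]{R}. So the inequalities of Theorems \ref{Log}, \ref{Hardy}, \ref{Third} and \ref{Lp} hold for finite sums on such a group, with the same proofs. For instance, the Bohr compactification of the line gives
\[
\sum_{j=1}^N\frac{|c_j|}j\le\pi\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\bigg|\sum_{j=1}^Nc_je^{i\lambda_jt}\bigg|\,dt
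\]
for all real $\lambda_1<\dots<\lambda_N$.

\section{Examples}\label{Examples}

The first example is the classical one for Hardy's inequality. It completes the proof of Theorem \ref{Hardy}.

\begin{ex}\label{ExSharp}
Let $f_r=(1-rz)^{-1}$ with $0<r<1$. Given $B<\pi$, inequality \eqref{MPS} fails for a partial sum of $f_r$ when $r$ is close enough to $1$.
\end{ex}

\begin{proof}
The coefficients satisfy $\sum_{j\ge1}r^{j-1}/j\ge\log\frac1{1-r}$. Since
\[
|1-re^{i\theta}|^2=(1-r)^2+4r\sin^2(\theta/2),
\]
we have
\[
\|f_r\|_1\le\frac1\pi\bigg(1+\frac1{\sqrt r}\int_{1-r}^\pi\frac{d\theta}{2\sin(\theta/2)}\bigg)=\frac1\pi\log\frac1{1-r}+O(1)
\]
as $r\to1$. For each $r$, the partial sums converge uniformly to $f_r$.
\end{proof}

The next shows why the ordering used in (\ref{JT}) does not work here.

\begin{ex}\label{ExFejer}
Inequality \eqref{MPS} fails for every $B$ if the numbers $|c_j|$ are rearranged in decreasing order.
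\end{ex}

\begin{proof}
The Fej\'er kernel $\sum_{|k|<n}(1-|k|/n)z^k$ has $L^1$ norm $1$, and at least $n$ of its coefficients are $1/2$ or larger. The rearranged sum is therefore at least $\frac12\log n$.
\end{proof}

Finally, $J=O(1)$ for $D_N$, so (\ref{Dirichlet}) shows that the constant $4/\pi^2$ in Theorem \ref{Sharp} is best possible. To obtain this constant for all frequencies, it remains to treat spectra for which $J$ is not $o(\log N)$. One such spectrum is $a_j=-\lfloor N^2/j\rfloor$, $1\le j\le N$, for which $d_j$ is comparable to $N^2/j$. For that class as a whole, Theorem \ref{Third} is the best bound proved here.

\end{document}
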